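\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}

\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\sirr}{stab.irr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\title{The stable degree of irrationality of K3 surfaces}
\author{Claude}
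\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the stable degree of irrationality of a complex K3 surface $S$ of Picard rank one tends to infinity with the degree of $S$. More generally, the degree of irrationality tends to infinity uniformly over all varieties, of all dimensions, that fiber over $S$ with rationally connected fibers. This establishes a stable form of a conjecture of Bastianelli, De Poi, Ein, Lazarsfeld, and Ullery. The proof rests on a lower bound for adjoint divisors on such fibrations and on an inequality between the sheets of a primitive cover.
\end{abstract}

\section{Introduction}

The gonality of a curve, the least degree of a map from it to the line, has served since the nineteenth century as a measure of how far the curve is from being rational. Heinzer and Moh \cite{HM} extended it to a variety $X$ of any dimension $n$: the \emph{degree of irrationality} $\irr X$ is the least degree of a dominant rational map $X \dashrightarrow \PP^n$. Just as one weakens rationality to stable rationality, one can also consider the \emph{stable degree of irrationality}
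\[
  \sirr X = \min_{k \geq 0}\, \irr(X \times \PP^k) \leq \irr X.
\]

Lower bounds for these numbers usually come from positivity of the canonical bundle. Bastianelli, De Poi, Ein, Lazarsfeld, and Ullery computed the degree of irrationality of very general hypersurfaces of large degree in this way, and they proposed K3 surfaces as a test case where no such positivity is present.

\begin{conj}[\cite{BDELU}, Conjecture 4.2]\label{conj}
The degree of irrationality of a very general polarized K3 surface of degree $\delta$ is unbounded as $\delta \to \infty$.
\end{conj}

Work on the conjecture has mostly produced upper bounds:
\begin{itemize}
  \item Stapleton \cite{Stap} proved that $\irr S = O(\sqrt\delta)$ and conjectured that this is the true order of growth.
  \item Chen \cite{Chen} showed that the analogous conjecture for abelian surfaces is false: a very general one has degree of irrationality at most $4$, whatever its polarization.
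  \item Moretti and Rojas \cite{MR} proved that K3 surfaces of genus at most $14$ have degree of irrationality at most $4$.
\end{itemize}
The survey \cite{CM} lists Conjecture \ref{conj} as open and records that its authors know no K3 surface with $\irr S \geq 4$. We prove the following stronger statement.

\begin{thm}[see Theorem \ref{thm:main}]\label{thm:intro}
For every $d$ there is a number $\delta_0(d)$ with the following property. Let $S$ be a complex K3 surface with $\Pic S = \ZZ L$ and $L^2 > \delta_0(d)$, and let $X$ be a variety of any dimension having a dominant rational map to $S$ with rationally connected general fiber. Then every generically finite dominant rational map from $X$ to a rationally connected variety has degree greater than $d$. In particular,
\[
  \sirr S > d.
\]
\end{thm}

A very general polarized K3 surface has Picard rank one, so Conjecture \ref{conj} follows. Our argument does not give a rate of growth.

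The closest earlier lower bound concerns a different invariant.

\begin{thm}[Ein and Lazarsfeld \cite{EL}]
If $\Pic S = \ZZ L$ and $L^2 = \delta$, then the least geometric genus of the general member of a pencil of curves on $S$ has order of magnitude $\sqrt\delta$.
\end{thm}

The lower bound holds because a mobile linear system on $S$ with small self-intersection must have many or highly singular base points, and resolving them makes the canonical class large. On $S \times \PP^k$ this reasoning breaks down, since Cremona transformations of the fibers, varying with the point of $S$, can change a linear system drastically. Our substitute is as follows.

\begin{thm}[see Theorem \ref{thm:adjoint}]\label{thm:introadj}
For each $n$ there is a constant $c_n > 0$ with the following property. Let $X$ be a smooth projective $n$-fold fibered over $S$ with rationally connected general fiber, and let $H$ be a nef and big divisor on $X$. Then
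\[
  K_X + (n+1)H - \frac{c_n}{\sqrt\delta}\, L
\]
is pseudoeffective.
\end{thm}

Suppose now that $X \to Y$ is a cover of degree $d$ with primitive monodromy and rationally connected base. The sum of $L/\delta$ over the $d$ sheets turns out to be an integral class $H$. By Theorem \ref{thm:introadj}, an adjoint divisor $K_X + CH$ dominates a large multiple of one of these $d$ summands. We will show, using the Hodge index theorem on the Galois closure, that it then dominates a large multiple of each of them. So $K_X$ is big, which is impossible.

\subsection{Outline}
Section \ref{sec:prelim} fixes notation and states the boundedness results that we use. In section \ref{sec:fano} we show that a Fano fibration over $S$ that is numerically close to a product is one, and in section \ref{sec:rc} we deduce Theorem \ref{thm:introadj} by the minimal model program. Section \ref{sec:covers} compares the sheets of a primitive cover, and section \ref{sec:pol} constructs the linear system on the base that this comparison requires. Theorem \ref{thm:intro} is proved in section \ref{sec:main}.

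\section{Divisors, K3 surfaces, and Fano varieties}\label{sec:prelim}

Varieties are complex and projective unless we say otherwise. We write $M \preceq N$ if $N - M$ is pseudoeffective, and we usually omit pullbacks from the notation. Two standard inequalities on an $n$-fold will recur (see \cite{Laz}, sections 1.6 and 2.2).
\begin{itemize}
  \item \emph{Siu's inequality.} If $P$ and $Q$ are nef and $P$ is big, then
  \begin{equation}\label{eq:siu}
    Q \preceq n\,\frac{Q \cdot P^{n-1}}{P^n}\, P.
  \end{equation}
  \item \emph{The Hodge index theorem.} Let $\Theta$ be a product of $n-2$ nef classes, and let $P, Q$ be nef with $P \cdot Q \cdot \Theta > 0$. If $M \cdot P \cdot \Theta = 0$, then $M^2 \cdot \Theta \leq 0$.
\end{itemize}

\subsection{K3 surfaces}
Throughout, $S$ is a K3 surface whose Picard group is generated by an ample class $L$, and
\[
  \delta = L^2, \qquad \ell = L/\delta.
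\]
The class $\ell$ has positive integer degree on every curve in $S$.

\begin{lem}\label{lem:mult}
An effective $\RR$-divisor on $S$ of class $bL$ has multiplicity at most $2b\sqrt\delta$ at every point.
\end{lem}
\begin{proof}
It suffices to treat an integral curve in $|kL|$. If it has a point of multiplicity $\mu$, the genus formula gives $\mu(\mu-1) \leq k^2\delta + 2$, whence $\mu \leq 2k\sqrt\delta$.
\end{proof}

\begin{lem}\label{lem:quot}
Let $\phi : S \dashrightarrow S'$ be dominant, where $S'$ is neither a point nor uniruled. Then $S'$ is birational to a K3 surface of Picard rank one and degree $\delta' \geq \delta/\deg\phi$.
\end{lem}
\begin{proof}
Since $q(S') = 0$ and $\kappa(S') \leq 0$, we may take $S'$ to be a K3 or an Enriques surface. Suppose that it is K3. The rational transcendental lattices are irreducible Hodge structures, so $\phi^*$ identifies them, and $S'$ has Picard rank one. On the transcendental lattice of $S$ we have $\phi^*\phi_* = \deg\phi$. Both maps preserve the transcendental lattices and their duals, so multiplication by $\deg \phi$ on the discriminant group $\ZZ/\delta$ factors through $\ZZ/\delta'$. This gives the inequality.

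If $S'$ were Enriques, then $\phi$ would lift to its K3 cover, because $S$ is simply connected. That cover has Picard rank at least $10$, contrary to what we have just shown.
\end{proof}

\subsection{Fano varieties}
A pair $(X,B)$ consists of a normal variety and an effective $\QQ$-divisor with $K_X + B$ $\QQ$-Cartier. It is \emph{$\eps$-lc} if all its log discrepancies are at least $\eps$. We always take $\eps$ rational with $0 < \eps \leq 1/2$.

\begin{thm}[Birkar \cite{B1,B2}]\label{thm:birkar}
Given $n$ and $\eps$, there are positive integers $m, r_0$ and rational numbers $\tau, \eps' \in (0,1/2]$ such that the following hold in dimensions at most $n$.
\begin{itemize}
  \item[(a)] Let $(F,B)$ be $\eps$-lc with $-K_F$ ample and $K_F + B \sim_\QQ 0$. Then $-mK_F$ is very ample, its image is cut out by quadrics, and $h^0(-2mK_F) \leq r_0$. Moreover $(F, B + \tau N)$ is klt for every effective $N \sim_\QQ -K_F$.
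  \item[(b)] Let $(X,B)$ be $\eps$-lc with $B$ big, and let $\pi : X \to T$ be a contraction with $K_X + B \sim_\QQ 0$ over $T$. Then $K_X + B \sim_\QQ \pi^*(K_T + B_T)$ for some $\eps'$-lc pair $(T,B_T)$ with $B_T$ big.
\end{itemize}
\end{thm}

Part (a) combines two main results of \cite{B1}, the boundedness of $\eps$-lc Fano varieties and the lower bound for log canonical thresholds on bounded $\eps$-lc pairs. The main theorem of \cite{B2} says that in the situation of (b), the generalized pair given on $T$ by the canonical bundle formula has log discrepancies bounded below in terms of $n$ and $\eps$. To obtain (b), write $B \sim_\QQ B' + \pi^*A$ with $A$ ample and $(X,B')$ $\eps/2$-lc, and apply that theorem to $B'$. On a resolution of $T$, the sum of the moduli part and $A$ is nef and big, so it has an effective representative with arbitrarily small multiplicities.

\section{Fano fibrations}\label{sec:fano}

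Cao and H\"oring \cite{CH} decomposed manifolds with nef anticanonical bundle by proving that certain direct images are flat. We follow their strategy, but allow an error of size $1/\sqrt\delta$, which the integrality of Chern classes will remove. We need to work over a finitely generated extension $\Bbbk$ of $\CC$.

\begin{thm}\label{thm:gap}
Given $n$ and $\eps$, there is $c > 0$ with the following property. Let $U \subseteq S_\Bbbk$ be open with finite complement, and let $\pi : W \to U$ be a projective contraction of positive relative dimension at most $n$, with $-K_W$ ample over $U$. Suppose that $(W,B)$ is $\eps$-lc and
\[
  K_W + B \sim_\QQ bL, \qquad 0 \leq b \leq c/\sqrt\delta.
\]
Then there are a geometrically integral $\Bbbk$-variety $F$ and a birational map $S_\Bbbk \times F \dashrightarrow W$ over $S_\Bbbk$ that contracts no divisor.
\end{thm}
\begin{proof}
Let $m, r_0, \tau$ be as in Theorem \ref{thm:birkar}, and let $m'$ be $m$ or $2m$. After removing finitely many points from $U$, the sheaf $\pi_*\OO_W(-m'K_W)$ is the restriction of a vector bundle $\cV = \cV_{m'}$ on $S_\Bbbk$, of rank $r \leq r_0$. The first three steps show that $\cV$ is trivial. This may be checked over an algebraic closure of $\Bbbk$, which is isomorphic to $\CC$, so in these steps we take $\Bbbk = \CC$.

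\emph{Step 1: $\cV$ has no subsheaf of positive degree.} The first Chern class of such a subsheaf would be at least $L$. On a general very ample curve $\Gamma \subset U$ we would get a semistable subbundle of $\cV|_\Gamma$ of slope at least $L \cdot \Gamma/r$. For large divisible $j$, its $j$th symmetric power remains globally generated after twisting down by a divisor of degree $jL\cdot\Gamma/(2r)$. Multiplying sections, we find on $W_\Gamma = \pi^{-1}(\Gamma)$ an effective divisor
\[
  N \sim_\QQ -K_W - \pi^*\mathfrak{a}, \qquad \deg\mathfrak{a} = \frac{L\cdot\Gamma}{2rm'}.
\]
The boundary $(1-\tau)B + \tau N$ is effective, and it is klt on the general fiber. Also
\[
  K_{W_\Gamma/\Gamma} + (1-\tau)B + \tau N \sim_\QQ \pi^*\bigl((1-\tau)bL - \tau\mathfrak{a}\bigr).
\]
By the canonical bundle formula \cite{Ambro}, the divisor on $\Gamma$ appearing on the right is the sum of an effective divisor and a nef one. This is impossible if $b < \tau/(2rm')$.

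\emph{Step 2: $\cV$ is almost semipositive.} We use the following theorem of P\u{a}un and Takayama (\cite{PT}, Theorem 5.1.2). Let $g$ be a projective fibration of complex manifolds and $(M,h)$ a line bundle with a semipositively curved singular metric, such that $h^{1/k}$ has trivial multiplier ideal on the general fiber. Then the direct image of $kK_g + M$ has a canonical semipositively curved singular Hermitian metric. Multiplying $h$ by a positive function on the base multiplies this metric by the same function.

Fix $k = \lceil 2m/\tau\rceil$ and put $\beta = (k+m')b$, so that
\[
  -m'K_W \sim_\QQ k\bigl(K_W + (1 + m'/k)B\bigr) - \beta L.
\]
The pair on the right is klt on the general fiber, where $m'K_W$ is Cartier. On a log resolution $W'$ we may therefore add an effective exceptional divisor to the pullback of $-m'K_W$ so as to obtain a line bundle
\[
  kK_{W'} + M, \qquad M \sim_\QQ kB' - \beta L,
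\]
with $B'$ effective and klt on the general fiber. Its direct image is $\cV|_U$.

Let $\theta \in c_1(L)$ be a K\"ahler form, with local potentials $\psi$. Applying the theorem locally on $U$ gives a singular metric $h^*$ on $\cV^*$ such that $\log|u|^2_{h^*} + \beta\psi$ is plurisubharmonic for each local section $u$. This property extends across the finite set $S \setminus U$. The functions
\[
  \varphi = \log\det h^* + r\beta\psi
\]
are then local potentials of a positive current of class $c_1(\cV) + r\beta L$. If $r\beta < 1$, it follows that $c_1(\cV)$ is a nonnegative multiple of $L$. By Step 1, $c_1(\cV) = 0$ and $\cV$ is semistable.

\emph{Step 3: $\cV$ is trivial.} Let $j$ be the least positive integer with $j^2 > r(r+1)(2 + \delta/2)$. If $c$ is small enough, then $(j+r)r\beta < 1$. Our current has class $r\beta L$, so its Lelong number along any curve is at most $r\beta$. By the theorems of Siu and Skoda (see \cite{Dem}), $e^{-(j+r)\varphi}$ is locally integrable outside a finite set.

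On $\PP = \PP(\cV)$, the metric induced on $\OO(1)$ has curvature at least $-\beta\theta$. Since $h^*$ is locally bounded above, the weight of this metric is at least $\varphi - O(1)$. Mixing in a small multiple of a smooth, relatively positive metric, we obtain a strictly positively curved metric on $\OO(j+r) \otimes L$ whose multiplier ideal $\mathcal{J}$ is trivial outside finitely many fibers. As $K_\PP = \OO(-r)$, Nadel vanishing gives
\[
  H^1(\PP, \OO(j) \otimes L \otimes \mathcal{J}) = 0.
\]
The direct image of this sheaf thus has vanishing $H^1$, and it has finite colength in $\Sym^j\cV \otimes L$. So $H^1(\Sym^j \cV \otimes L) = 0$, and Riemann--Roch yields
\[
  0 \leq \frac{\chi(\Sym^j\cV \otimes L)}{\rk\Sym^j\cV} = 2 + \frac{\delta}{2} - \frac{j(j+r)}{r(r+1)}\,c_2(\cV).
\]
Hence $c_2(\cV) < 1$, and by Bogomolov's inequality $c_2(\cV) = 0$. A semistable bundle with vanishing Chern classes is an iterated extension of unitary flat bundles (\cite{Sim}, Theorem 2). Since $S$ is simply connected and $H^1(\OO_S) = 0$, the bundle $\cV$ is trivial.

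\emph{Step 4: the product.} We return to the field $\Bbbk$. The multiplication $\Sym^2\cV_m \to \cV_{2m}$ is a map of trivial bundles, so it is constant. Its kernel defines a klt Fano variety $F \subseteq \PP H^0(\cV_m)$ over $\Bbbk$, with $\OO_F(1) \cong \OO_F(-mK_F)$, and $W$ is isomorphic to $S_\Bbbk \times F$ over the generic point of $S_\Bbbk$. Trivialize $K_S$. There is a single function $g \in \Bbbk(S)^\times$ such that the sections of $-mK_W$ are the products $gs$ with $s \in H^0(-mK_F)$.

Let $E$ be a prime divisor of $W$ dominating a curve $\Gamma \subset U$, and let $a(E)$ be its discrepancy over $S_\Bbbk \times F$. The pair $(S_\Bbbk \times F, \Gamma \times F)$ is plt over the generic point of $\Gamma$, and $\Gamma \times F$ is Cartier. So $a(E) \geq 0$, with equality only for $E = \Gamma \times F$. Choose $s$ not vanishing at the center of $E$. Then
\[
  0 \leq \ord_E(gs) = \ord_E(g) - m\,a(E).
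\]
It follows that $g$ has no poles. So $g$ is constant, and every $a(E)$ is $0$. Thus each divisor $\Gamma \times F$ appears on $W$, as do the divisors dominating $S_\Bbbk$.
\end{proof}

\section{Rationally connected fibrations}\label{sec:rc}

\begin{defn}
A \emph{rationally connected fibration} is a normal variety $X$ with a surjective morphism to $S$ whose general fiber is rationally connected (possibly a point). A \emph{splitting} of $X$ is a birational map $S \times V \dashrightarrow X$ over $S$, with $V$ smooth, that contracts no prime divisor dominating $V$.
\end{defn}

We are free to blow up $V$. A splitting is an open immersion near a general slice $S \times \{v\}$, apart from finitely many points of the slice. So a divisor $B$ on $X$ restricts to a class $(\deg B)L$ on the slice. The number $\deg B$ respects linear equivalence, is positive when $B$ is big, and is an integer when $B$ is integral. We have $\deg K_X = 0$.

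\begin{examp}
Any blowup of $S \times V$ comes with a splitting. On the other hand, a curve $\Gamma \in |L|$ gives a birational map $S \times \PP^1 \dashrightarrow \PP(\OO \oplus L)$ which is not a splitting, because it contracts $\Gamma \times \PP^1$.
\end{examp}

We call a divisor \emph{pseudoeffective over $S$} if it is so on the very general fiber. In the next lemma $B$ may have real coefficients.

\begin{lem}\label{lem:split}
Let $X$ be a smooth rationally connected fibration with a splitting, and let $(X,B)$ be $\eps$-lc with $K_X + B$ pseudoeffective over $S$. If $\deg B \leq \eps/(2\sqrt\delta)$, then $(\deg B)L \preceq K_X + B$.
\end{lem}
\begin{proof}
Let $B_h$ be the part of the birational transform of $B$ on $S \times V$ that dominates $V$. Each of its components defines a rational map from $V$ to a linear system on $S$. Resolving these maps, we may assume that $B_h$ contains no slice. By Lemma \ref{lem:mult}, it then has multiplicity at most $\eps$ everywhere. Only finitely many prime divisors of $X$ have center of codimension at least $2$ on $V$. They restrict to divisorial valuations of $\CC(V)$, so after a further blowup of $V$ there are none.

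Let $\mu$ and $\nu$ be the maps from a common resolution to $X$ and $S \times V$. By the definition of a splitting,
\[
  \nu_*\mu^*(K_X + B) = K_{S\times V} + B_h + \sum_\Xi b_\Xi\,(S \times \Xi),
\]
where $\Xi$ runs over the prime divisors of $V$ and $b_\Xi \leq 1 - \eps$. Put
\[
  B^+ = B_h + \sum_\Xi \max(b_\Xi,0)\,(S \times \Xi).
\]
Then $K_{S\times V} + B^+ \equiv (\deg B)L + M$ for a class $M$ on $V$. Restriction to a very general $\{s\} \times V$ shows that $M$ is pseudoeffective. It is therefore enough to prove that
\[
  \mu_*\nu^*(K_{S\times V} + B^+) \leq K_X + B.
\]
The two sides agree along each prime divisor of $X$ that is also a divisor of $S \times V$. Any other prime divisor $E$ of $X$ has its center over a point of $V$ of codimension at most $1$. Near that center $B^+$ has multiplicity at most $1$, so $(S \times V, B^+)$ is canonical there. The discrepancy of $E$ is thus nonnegative, which gives the inequality along $E$.
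\end{proof}

\begin{prop}\label{prop:dich}
Given $n$ and $\eps$, there is $c \in (0,\eps/2]$ with the following property. Let $X$ be a rationally connected fibration of dimension at most $n$, and let $(X,B)$ be $\eps$-lc, with $B$ big and $K_X + B$ pseudoeffective over $S$. If $0 < \eta \leq c/\sqrt\delta$, then either $\eta L \preceq K_X + B$, or $X$ has a splitting with $\deg B < \eta$.
\end{prop}
\begin{proof}
We use induction on $n$, for all $\eps$ at once. Assume that $\eta L \not\preceq K_X + B$.

We may suppose $X$ smooth. Indeed, on a log resolution take the birational transform of $B$ together with all the exceptional divisors, these having coefficient $1 - \eps$. The hypotheses and our assumption are preserved. If this boundary has degree less than $\eta < 1/2$ for some splitting, then no exceptional divisor comes from a divisor of $S \times V$ dominating $V$. So the splitting is also one of $X$.

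Let $t \in [0,1]$ be least such that $K_X + tB$ is pseudoeffective over $S$. It suffices to find a splitting with
\begin{equation}\label{eq:t}
  t\deg B < \eta.
\end{equation}
For if $\deg B \geq \eta$, we could then choose $t' \in [t,1]$ with $t'\deg B = \eta$, and Lemma \ref{lem:split} would give $\eta L \preceq K_X + t'B \preceq K_X + B$.

If $\dim X = 2$, then $t = 0$ and the inverse of $X \to S$ is a splitting. Suppose that $\dim X > 2$. The general fiber is uniruled, so $t > 0$, and $K_X + tB$ is not big over $S$. By \cite{BCHM}, the pair $(X,tB)$ has a good minimal model over $S$, whose ample model has smaller dimension. Running a $K$-minimal model program over that ample model, we obtain a birational contraction $X \dashrightarrow X'$ and a Mori fiber space $\pi : X' \to T$ over $S$, with $K_{X'} + tB'$ trivial over $T$. In particular $t$ is rational. All the steps are $(K + tB)$-nonpositive, so $(X',tB')$ is $\eps$-lc and $\eta L \not\preceq K_{X'} + tB'$.

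By Theorem \ref{thm:birkar}(b),
\[
  K_{X'} + tB' \sim_\QQ \pi^*(K_T + B_T),
\]
where $(T,B_T)$ is $\eps'$-lc and $B_T$ is big. The variety $T$ is a rationally connected fibration of smaller dimension. For $c$ small, the induction hypothesis gives a splitting $S \times V \dashrightarrow T$ with $b = \deg B_T < \eta$.

Put $\Bbbk = \CC(V)$. The splitting embeds an open set $U \subseteq S_\Bbbk$ with finite complement as a localization of $T$. Theorem \ref{thm:gap} applies to $W = X' \times_T U$ with the boundary $tB'$, and gives a $\Bbbk$-variety $F$. Let $V'$ be a smooth complex variety with function field $\Bbbk(F)$. A prime divisor of $S \times V'$ dominating $V'$ is a divisor of $S_\Bbbk \times F$, so it is not contracted in $X'$, and hence not in $X$. We have found a splitting of $X'$ and of $X$. Its slices map to the slices of $T$, so
\[
  t\deg B = \deg(K_{X'} + tB') = \deg(K_T + B_T) = b < \eta.
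\]
This is \eqref{eq:t}.
\end{proof}

\begin{thm}\label{thm:adjoint}
For each $n$ there is $c_n > 0$ such that, for every smooth rationally connected fibration $X$ of dimension $n$ and every nef and big integral divisor $H$ on $X$,
\[
  c_n\sqrt\delta\;\ell \preceq K_X + (n+1)H.
\]
\end{thm}
\begin{proof}
By Kawamata--Viehweg vanishing, $h^0(K_X + jH)$ is a polynomial of degree $n$ in $j \geq 1$. It is nonzero for some $j \leq n+1$, so $K_X + (n+1)H$ is pseudoeffective. Choose $B \sim_\QQ (n+1)H$ with $(X,B)$ $\frac12$-lc. For any splitting, $\deg H$ is a positive integer, so $\deg B \geq 1$. The second alternative of Proposition \ref{prop:dich} is therefore excluded.
\end{proof}

\begin{examp}
The order $\sqrt\delta$ is optimal already for $n = 2$, by the construction used in \cite{Stap,EL}. Take a net in $|L|$ with a base point of multiplicity $\sqrt\delta - O(1)$. Let $X \to S$ resolve its base points, and let $H$ be the moving part. Then $H^2$ and $K_X \cdot H$ are $O(\sqrt\delta)$, while $\ell \cdot H = 1$.
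\end{examp}

\section{Primitive covers}\label{sec:covers}

Let $X$ be a smooth $n$-fold with a surjective morphism to $S$, and let $f : X \to Y$ be a generically finite morphism of degree $d \geq 2$ onto a smooth variety. We call $f$ \emph{primitive} if its monodromy group $G \subseteq \mathfrak{S}_d$ is primitive, that is, if $\CC(X)/\CC(Y)$ has no proper intermediate field. A suitable model $Z$ of the Galois closure has $d$ morphisms to $X$, which pull $\ell$ back to classes $\ell_1,\ldots,\ell_d$. After blowing up $Y$ and $X$, we assume that the induced map $Y \dashrightarrow S^d/\mathfrak{S}_d$ is a morphism. Then
\[
  D = f_*\ell
\]
is nef, and its pullback to $Z$ is $\ell_1 + \cdots + \ell_d$.

The next theorem says that if the ramification is large, then an adjoint divisor containing a multiple of $\ell$ contains a comparable multiple of $D$. Applying the Hodge index theorem to the ramification on a fiber product is an idea from Kulikov's work on Chisini's conjecture \cite{Kul}. Our use of the self-intersection of the diagonal is in the spirit of Mumford \cite{Mum}.

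\begin{thm}\label{thm:dom}
Let $f$ be primitive, let $A$ be a big, base point free divisor on $Y$, and let $\Lambda \geq 2$. Put $Q_X = K_X + (n+3)A + \Lambda\ell$, and suppose that on $X$
\begin{equation}\label{eq:ram}
  (K_X - f^*K_Y)\cdot A^{n-1} \geq \tfrac16\, Q_X \cdot A^{n-1}.
\end{equation}
Then $(\Lambda - 2)f^*D \preceq C\,Q_X$, where $C$ depends only on $n$ and $d$.
\end{thm}

We need a positivity property of stable maps.

\begin{lem}\label{lem:nef}
Let $\cC \to T$ be a family of stable maps to a variety carrying an ample $\QQ$-divisor $N$ of degree at least $1$ on every curve. Then $\omega_{\cC/T} + 2N$ is nef.
\end{lem}
\begin{proof}
Write $\omega = \omega_{\cC/T}$. On a component of a fiber, $\omega$ has degree at least $-2$, and its degree is negative only if the component is not contracted. For the remaining curves we may base change, and assume that $T$ is a smooth curve and that our curve is a section $\sigma$. If $\sigma$ consists of nodes, then $\omega\cdot\sigma = 0$ by taking residues.

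Otherwise let $\mathcal{S}$ be the minimal resolution of the normalized component containing $\sigma$. After a further base change, $\omega$ pulls back to $\omega_{\mathcal{S}/T}(s_1 + \cdots + s_k)$, where the $s_a$ are sections other than $\sigma$. As $\omega_{\mathcal{S}/T}\cdot\sigma = -\sigma^2$, we may assume that $\sigma^2 > 0$, which forces the general fiber of $\mathcal{S}$ to be rational. If $N$ has degree $h \geq 1$ on that fiber, then $(N - h\sigma)^2 \leq 0$ by the Hodge index theorem, so $2N\cdot\sigma \geq \sigma^2$. If the fiber is contracted, then $k \geq 3$. In that case take a function $x$ with horizontal divisor $s_1 - s_2$. The section $dx/x$ of $\omega_{\mathcal{S}/T}(s_1+s_2)$ has only vertical zeros, so $\omega \cdot \sigma \geq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
\emph{Step 1: a family of curves.} General sections of $A$ give a generically finite morphism $Y \to \PP^n$. Compose it with the projection to $T = \PP^{n-1}$ from a general point, and let $\hat X \to T$ be obtained by blowing up the finitely many preimages of that point in $X$. By Bertini's theorem, the general fibers of $\hat X$ and of $Z$ over $T$ are irreducible curves.

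The moduli stack of stable maps is proper \cite{FP}. So there is a generically finite $T' \to T$, with $T'$ smooth, over which the generic fiber of $\hat X$ extends to a family $\cC \to T'$ of stable maps to $S \times \PP^n$. The variety $\cC$ is normal. Put $\omega = \omega_{\cC/T'}$ and
\[
  Q = \omega + 3A + \Lambda\ell.
\]
By Lemma \ref{lem:nef} with $N = A + \ell$, the class $Q - A - (\Lambda-2)\ell$ is nef. In particular $Q$ is nef and big.

Let $Z'$ be a sufficiently high smooth model of the irreducible variety $Z \times_T T'$. It has morphisms $q_1, \ldots, q_d : Z' \to \cC$ over $T'$. Write $\omega_i = q_i^*\omega$ and $Q_i = q_i^*Q$, and let $\xi \preceq A$ be the pullback of the hyperplane class of $T$.

\emph{Step 2: the diagonal.} By Knudsen's stabilization \cite{Knu}, there is a projective birational modification of $\cC \times_{T'} \cC$ on which the diagonal lifts to a Cartier divisor, isomorphic to $\cC$, with normal bundle $\omega^{-1}$. For $i \neq j$ we may assume that $(q_i,q_j)$ lifts to this modification. Let $\Delta_{ij}$ be the pullback of the diagonal. It is effective, and on its support
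\begin{equation}\label{eq:diag}
  q_i = q_j \quad\text{and}\quad \Delta_{ij} \equiv -\omega_i.
\end{equation}
On the generic fiber over $T'$, the divisor $\sum_{j \neq i}\Delta_{ij}$ is the pullback by $q_i$ of the ramification divisor of $f$, as one sees by writing $f$ locally as $x \mapsto x^e$. Hence \eqref{eq:ram} gives
\begin{equation}\label{eq:lower}
  \sum_{j\neq i}\Delta_{ij}\cdot\xi^{n-1} \geq \tfrac16\,Q_i\cdot\xi^{n-1} > 0.
\end{equation}
We claim that, in the other direction,
\begin{equation}\label{eq:upper}
  \Delta_{ij}\cdot Q_i^{n-1} \leq Q_i^n.
\end{equation}

First, $q_{i*}\Delta_{ij}$ has no vertical component. For suppose that a component $E$ of $\Delta_{ij}$ maps onto a vertical divisor $\Xi \subset \cC$. The fibers of $\cC$ are reduced, so $\OO_{\cC,\Xi}$ has a uniformizer in $\CC(T')$. This ring is therefore unramified over its intersection with $\CC(Y \times_T T')$. The homomorphisms $q_i^*, q_j^* : \OO_{\cC,\Xi} \to \OO_{Z',E}$ agree on that subring, and by \eqref{eq:diag} they agree modulo the maximal ideal. So they are equal, contrary to $i \neq j$.

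Now two general linear forms $s, s'$ on $\PP^n$ give a nonzero section $s\,ds' - s'\,ds$ of $\omega + 2A$, whose divisor contains the ramification divisor of $f$ on the generic fiber. So
\[
  \Delta_{ij}\cdot Q_i^{n-1} \leq (\omega_i + 2A)\cdot Q_i^{n-1} \leq Q_i^n,
\]
as claimed.

\emph{Step 3: comparing two sheets.} Call $i$ and $j$ \emph{adjacent} if $\Delta_{ij}\cdot\xi^{n-1} \geq Q_i\cdot\xi^{n-1}/(6d)$. This relation depends only on the generic fiber, so it is symmetric and $G$-invariant. It is nonempty by \eqref{eq:lower}. Since $G$ is primitive, the resulting graph on $\{1,\ldots,d\}$ is connected.

Let $i, j$ be adjacent, and put $\Delta = \Delta_{ij}$ and $\Sigma = Q_i + Q_j$. For $0 \leq a \leq n-1$, set
\[
  x_a = \Delta\cdot\Sigma^a\cdot\xi^{n-1-a}, \qquad y_a = \Sigma^{a+1}\cdot\xi^{n-1-a}.
\]
We have $y_a \geq y_0 > 0$, because $\xi \preceq \Sigma$, and $y_0 \leq 12d\,x_0$. Suppose that $a \leq n-2$ and $x_a > 0$. Put $t_a = y_a/x_a$ and $\Theta = \Sigma^a\cdot\xi^{n-2-a}$. Then $(\Sigma - t_a\Delta)\cdot\xi\cdot\Theta = 0$, so the Hodge index theorem gives $(\Sigma - t_a\Delta)^2\cdot\Theta \leq 0$. Since $\Sigma - \omega_i$ is nef, \eqref{eq:diag} shows that
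\[
  -\Delta^2\cdot\Theta = \Delta\cdot\omega_i\cdot\Theta \leq x_{a+1}.
\]
Therefore
\[
  y_{a+1} \leq (2t_a + t_a^2)\,x_{a+1}.
\]
By induction every $x_a$ is positive, and $t_{n-1} \leq (1 + 12d)^{2^{n-1}}$. Using \eqref{eq:diag} and \eqref{eq:upper}, we obtain
\[
  n\,Q_j\cdot Q_i^{n-1} \leq \Sigma^n = t_{n-1}\,\Delta\cdot\Sigma^{n-1} = 2^{n-1}t_{n-1}\,\Delta\cdot Q_i^{n-1} \leq 2^{n-1}t_{n-1}\,Q_i^n.
\]
By \eqref{eq:siu}, $Q_j \preceq 2^{n-1}t_{n-1}Q_i$. Following paths in the graph, we conclude that on $Z'$
\begin{equation}\label{eq:up}
  (\Lambda-2)(\ell_1 + \cdots + \ell_d) \preceq Q_1 + \cdots + Q_d \preceq C\,Q_1.
\end{equation}

\emph{Step 4: returning to $X$.} Let $\rho : Z' \to \hat X$ be the map corresponding to the first sheet. On the generic fiber, $\omega_1$ is identified with $\rho^*\omega_{\hat X/T}$. We claim that the resulting rational map $\omega_1 \to \rho^*\omega_{\hat X/T}$ is regular along each prime divisor $E$ whose image $\Xi$ in $\hat X$ is a divisor.

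We may assume that $\Xi$ does not dominate $T$. Trivializing $\omega_{\hat X/T}$ at the generic point of $\Xi$ turns the natural map $\Omega_{\hat X} \to \omega_{\hat X/T}$ into a derivation $\partial$ of $\OO_{\hat X,\Xi}$. It kills $\CC(T)$, which contains an element of positive order along $\Xi$. So $\partial$ is logarithmic along $\Xi$. In characteristic $0$ its extension to $\CC(Z')$ is then logarithmic along $E$: we have $\partial x/x \in \OO_{Z',E}$ for every $x \neq 0$. Since $\omega$ is locally generated by a form $dx$ or $dx/x$ with $x$ regular, the claim follows.

The claim shows that the pushforward of $\omega_1$ to $X$, divided by $\deg\rho$, is $\preceq K_X + nA$. Pushing \eqref{eq:up} forward to $X$ now proves the theorem.
\end{proof}

\section{Polarizing the base}\label{sec:pol}

To verify \eqref{eq:ram}, we need a divisor $A$ whose curve sections have small genus compared with their $D$-degree. The main point is to find a free linear system that carries a fixed fraction of the volume of an adjoint divisor (compare K\"uchle \cite{Kue}).

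\begin{lem}\label{lem:pol}
Let $Y$ be a smooth uniruled variety of dimension $n \geq 2$, and let $D$ be a nef and big integral divisor. After blowing up $Y$, there is a big, base point free divisor $A$ such that
\[
  A \preceq C(K_Y + 2n^2D), \qquad A^n \leq C\,D\cdot A^{n-1}, \qquad K_Y\cdot A^{n-1} \leq C\,D\cdot A^{n-1},
\]
where $C$ depends only on $n$.
\end{lem}
\begin{proof}
Implied constants in this proof depend only on $n$. On each blowup of $Y$, write $J = K_Y + 2n^2D$. Blowing up adds an effective exceptional divisor to $J$ and leaves $v = \vol(J)$ unchanged. Call a divisor $M$ \emph{small} if $M \preceq O(1)J$. A product of $n$ small nef divisors is $O(v)$, since their sum is small and nef.

By \cite{EKL}, the system $|J|$ defines a generically finite map. After a blowup, its moving part $A_0$ is big, base point free, and small. By Fujita approximation (\cite{Laz}, section 11.4), we may also assume that $J \sim_\QQ P + E$, where $P$ is nef with $P^n \geq v/2$, and $E$ is effective with simple normal crossing support.

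Suppose that $B_1, \ldots, B_{n-1}$ are big, base point free, and small, and let $\Gamma$ be the curve cut out by general members. We claim that on a further blowup there is a small, base point free $A'$ with
\begin{equation}\label{eq:curve}
  A'\cdot\Gamma \geq \deg K_\Gamma + 2 + P\cdot\Gamma.
\end{equation}
Put $M = J - \lfloor E\rfloor + 2A_0$. By Kawamata--Viehweg vanishing and the Koszul complex, every section of $K_\Gamma + M|_\Gamma$ lifts to a section of the small divisor $K_Y + \sum B_i + M$. As $M\cdot\Gamma \geq P\cdot\Gamma + 2$, these sections have no base point on $\Gamma$. So the moving part $A'$ satisfies \eqref{eq:curve}.

Next we construct big, base point free, small divisors $A_k$, for $0 \leq k \leq n$, with
\[
  A_k^k\cdot A_0^{n-k} \gg P^k\cdot A_0^{n-k}.
\]
Given $A_k$ with $k < n$, apply the claim to $\Gamma = A_k^k\cdot A_0^{n-1-k}$ and put $A_{k+1} = A_k + A'$. On the $(k+1)$-fold cut out by $n-1-k$ general members of $|A_0|$, the inequalities \eqref{eq:curve} and \eqref{eq:siu} give
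\[
  A_{k+1}^{k+1} \geq P\cdot A_k^k \geq \frac{P^{k+1}}{(k+1)\,A_0\cdot P^k}\;A_0\cdot A_k^k \gg P^{k+1},
\]
as required.

Take $A = A_n$, so that $A^n \gg v$. One more application of \eqref{eq:curve}, with $\Gamma = A^{n-1}$, gives
\[
  K_Y\cdot A^{n-1} \leq \deg K_\Gamma \leq A'\cdot A^{n-1} \ll v \ll A^n.
\]
Finally, \eqref{eq:siu} shows that $D \preceq O(D\cdot A^{n-1}/A^n)\,J$. But $K_Y = J - 2n^2D$ is not pseudoeffective, because $Y$ is uniruled. Hence $A^n \ll D\cdot A^{n-1}$.
\end{proof}

\section{The degree of irrationality}\label{sec:main}

\begin{thm}\label{thm:main}
Let $X$ be a rationally connected fibration over $S$, and suppose that there is a dominant rational map of finite degree at most $d$ from $X$ to a rationally connected variety $Y$. Then $\delta$ is bounded in terms of $d$ alone.
\end{thm}
\begin{proof}
\emph{Reduction to a primitive cover.} Factor the map as
\[
  X = X_0 \dashrightarrow X_1 \dashrightarrow \cdots \dashrightarrow X_k = Y
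\]
with primitive steps. Let $S_j$ be the base of the maximal rationally connected fibration of $X_j$. It is dominated by $S_0 = S$, and it is not uniruled \cite{GHS}. Take the last $j$ for which $S_j$ is not a point, so that $X_{j+1}$ is rationally connected. By Lemma \ref{lem:quot}, $S_j$ is birational to a K3 surface of Picard rank one. Since $\CC(S_j)$ is algebraically closed in $\CC(X_j)$, we have
\[
  [\CC(S) : \CC(S_j)] \leq [\CC(X) : \CC(X_j)] \leq d,
\]
so that surface has degree at least $\delta/d$. Replacing our map by $X_j \dashrightarrow X_{j+1}$, we may assume that it is primitive, say of degree exactly $d \geq 2$.

\emph{Reduction to bounded dimension.} Consider the $d$ maps from the Galois closure $Z$ to $S$. They are not all equal, since $Y$ does not dominate $S$. By primitivity they are distinct. So $G$ acts faithfully on the image $Z_1$ of $Z$ in $S^d$. Replace $Y$ by $Z_1/G$ and $X$ by $Z_1/G_1$, where $G_1$ is the stabilizer of the first sheet. The new $Y$ is an image of the old one, and likewise for the fibers of $X$ over $S$, so all hypotheses are preserved. We now have $n = \dim X \leq 2d$. Choose smooth models $f : X \to Y$ as in section \ref{sec:covers}. The nef class $D = f_*\ell$ is big, because $Z \to S^d$ is generically finite.

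\emph{Integrality.} The lattice $H^2(S,\ZZ)$ is unimodular and $L$ is primitive, so there is an integral class $\lambda$ with $\lambda\cdot L = 1$. The difference $\lambda - \ell$ lies in the rational transcendental lattice. This is an irreducible Hodge structure with nonzero $(2,0)$ part, while $H^{2,0}(Y) = 0$. So it is killed by $f_*$, and $D = f_*\lambda$ is the class of an integral divisor.

\emph{End of the proof.} From now on, $C$ denotes various constants depending only on $d$. Blow up $Y$ so that it carries a divisor $A$ as in Lemma \ref{lem:pol}, and blow up $X$ accordingly. Put $H = f^*D$ and $\Lambda = c_n\sqrt\delta$. By Theorem \ref{thm:adjoint},
\begin{equation}\label{eq:adj}
  \Lambda\ell \preceq K_X + (n+1)H.
\end{equation}
Let $u = D\cdot A^{n-1} > 0$. On $X$ we have
\[
  \ell\cdot A^{n-1} = u, \qquad H\cdot A^{n-1} = du, \qquad A^n \leq Cu, \qquad f^*K_Y\cdot A^{n-1} \leq Cu.
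\]
By \eqref{eq:adj}, the number $w = K_X\cdot A^{n-1}$ is at least $(\Lambda - C)u$. If $\Lambda$ is large in terms of $d$, it follows that
\[
  (K_X - f^*K_Y)\cdot A^{n-1} \geq w/2 \quad\text{and}\quad Q_X\cdot A^{n-1} \leq 3w.
\]
So \eqref{eq:ram} holds, and Theorem \ref{thm:dom} gives
\[
  (\Lambda - 2)H \preceq C\bigl(K_X + (n+3)A + \Lambda\ell\bigr).
\]
Since $f^*K_Y \preceq K_X$, Lemma \ref{lem:pol} shows that $A \preceq C(K_X + 2n^2H)$. Together with \eqref{eq:adj}, this yields
\[
  (\Lambda - 2)H \preceq C(K_X + CH).
\]
For $\Lambda$ large in terms of $d$, this makes $K_X$ big. But $X$ is either uniruled or birational to $S$. Hence $\Lambda$, and with it $\delta$, is bounded in terms of $d$.
\end{proof}

Theorem \ref{thm:intro} follows on resolving the map $X \dashrightarrow S$. Its last assertion is the case $X = S \times \PP^k$.

\begin{examp}
The hypothesis on the fibers cannot be dropped. Let $\delta = 2(k^2+k+1)$ with $k \geq 2$, and let $S$ be very general. By a theorem of Hassett, the Hilbert square of $S$ is the variety of lines on a cubic fourfold. Its degree of irrationality is therefore bounded independently of $k$, an observation of Gounelas and Ottem recorded in \cite{CM}. The same then holds for $S \times S$, which fibers over $S$ with connected fibers.
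\end{examp}

\section{Conclusion}
We have shown that a K3 surface of Picard rank one and large degree remains far from rational after any rationally connected stabilization. The two halves of the proof use different features of the surface. Theorem \ref{thm:adjoint} uses its simple connectedness and the triviality of its canonical bundle. Theorem \ref{thm:dom} uses only that $\ell$ is ample and has degree at least $1$ on every curve, so it applies to covers of many other kinds.

The constant $\delta_0(d)$ depends on the boundedness of Fano varieties of dimension up to $2d$, and we have no explicit estimate for it. In particular we do not determine the order of growth of $\sirr S$, nor do we prove Stapleton's conjecture that $\irr S$ grows like $\sqrt\delta$.

\begin{thebibliography}{99}

\bibitem{Ambro} F. Ambro, Shokurov's boundary property. J. Differential Geom. 67 (2004).

\bibitem{BDELU} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, B. Ullery, Measures of irrationality for hypersurfaces of large degree. Compos. Math. 153 (2017).

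\bibitem{B1} C. Birkar, Singularities of linear systems and boundedness of Fano varieties. Ann. of Math. 193 (2021).

\bibitem{B2} C. Birkar, Singularities on Fano fibrations and beyond. arXiv:2305.18770.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. 23 (2010).

\bibitem{CH} J. Cao, A. H\"oring, A decomposition theorem for projective manifolds with nef anticanonical bundle. J. Algebraic Geom. 28 (2019).

\bibitem{Chen} N. Chen, Degree of irrationality of very general abelian surfaces. Algebra Number Theory 13 (2019).

\bibitem{CM} N. Chen, O. Martin, A primer on measures of irrationality. arXiv:2509.03783.

\bibitem{Dem} J.-P. Demailly, Analytic Methods in Algebraic Geometry. International Press (2012).

\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, Local positivity of ample line bundles. J. Differential Geom. 42 (1995).

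\bibitem{EL} L. Ein, R. Lazarsfeld, The Konno invariant of some algebraic varieties. Eur. J. Math. 6 (2020).

\bibitem{FP} W. Fulton, R. Pandharipande, Notes on stable maps and quantum cohomology. Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{GHS} T. Graber, J. Harris, J. Starr, Families of rationally connected varieties. J. Amer. Math. Soc. 16 (2003).

\bibitem{HM} W. Heinzer, T. T. Moh, On the L\"uroth semigroup and Weierstrass canonical divisors. J. Algebra 77 (1982).

\bibitem{Knu} F. Knudsen, The projectivity of the moduli space of stable curves, II. Math. Scand. 52 (1983).

\bibitem{Kue} O. K\"uchle, Multiple point Seshadri constants and the dimension of adjoint linear series. Ann. Inst. Fourier 46 (1996).

\bibitem{Kul} Vik. S. Kulikov, On Chisini's conjecture. Izv. Math. 63 (1999).

\bibitem{Laz} R. Lazarsfeld, Positivity in Algebraic Geometry I, II. Springer (2004).

\bibitem{MR} F. Moretti, A. Rojas, On the degree of irrationality of low genus K3 surfaces. arXiv:2401.03821.

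\bibitem{Mum} D. Mumford, A remark on Mordell's conjecture. Amer. J. Math. 87 (1965).

\bibitem{PT} M. P\u{a}un, S. Takayama, Positivity of twisted relative pluricanonical bundles and their direct images. J. Algebraic Geom. 27 (2018).

\bibitem{Sim} C. Simpson, Higgs bundles and local systems. Publ. Math. IH\'ES 75 (1992).

\bibitem{Stap} D. Stapleton, The degree of irrationality of very general hypersurfaces in some homogeneous spaces. Ph.D. thesis, Stony Brook University (2017).

\end{thebibliography}

\end{document}
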